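\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathcal M}
\newcommand{\CZ}{\mu_{\rm CZ}}
\newcommand{\lk}{\operatorname{link}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title[Two Lagrange necks for mass ratios up to $1/80$]{Finite energy foliations through the first two Lagrange necks for mass ratios up to $1/80$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the planar circular restricted three-body problem with mass ratio $0<\mu\le 1/80$. This range contains the Earth--Moon system and every Sun--planet system. We prove that the regularized flow has a $3-2-3$ finite energy foliation at every energy between the first two Lagrange values, and a $3-2-3-2$ foliation slightly above the second. In particular, each Lyapunov orbit has infinitely many homoclinic orbits. Liu and Salom\~ao obtained these statements for $\mu$ below an unspecified threshold by letting $\mu\to0$. We work at a fixed mass ratio, where the first neck is not small, and control linking numbers by explicit inequalities. No computer assistance is used.
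\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In the planar circular restricted three-body problem, a massless particle is attracted by two primaries on circular orbits. We call them the Earth and the Moon. Their masses are $m=1-\mu$ and $\mu$, and in rotating coordinates they sit at $-\mu$ and $m$. The Hamiltonian is
\begin{equation}\label{eq:H}
H_\mu(p,q)=\tfrac12|p-iq|^2-\Omega(q),\qquad \Omega=\tfrac12|q|^2+\frac m{r_1}+\frac\mu{r_2},
\end{equation}
where $r_1,r_2$ are the distances to the Earth and the Moon. A neck between the primaries opens at the critical value $L_1$. A second neck, behind the Moon, opens at $L_2$.

Liu and Salom\~ao \cite{LS} showed that, for $\mu$ below some $\mu_*>0$, finite energy foliations organize the flow up to slightly above $L_2$. Their threshold comes from compactness arguments in the limit $\mu\to0$, so it is not known to cover any given mass ratio. This leads to the following question.

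\medskip
\emph{Do these foliations exist for the mass ratio $\mu\approx0.01215$ of the Earth and the Moon?}
\medskip

We show that they do, and that one can take $\mu_*=1/80$.

Finite energy foliations were introduced by Hofer, Wysocki and Zehnder \cite{HWZ}. The criterion that we use is due to Liu and Salom\~ao \cite{LS25}, who applied it to $\mu$ near $\frac12$ and then to Hill's lunar problem \cite{LSHill}. Below $L_1$, Birkhoff's retrograde orbit conjecture has recently been proved for all mass ratios, with computer assistance, in \cite{LSB} and \cite{Stab}. The paper \cite{LSB} also gives a $3-2-3$ foliation for every mass ratio at energies slightly above $L_1$. The contact condition at those energies was established in \cite{AFKP}. In all of these foliations the Lyapunov orbit is arbitrarily small, and its neck is described by the normal form at the equilibrium.

At a fixed mass ratio, that description does not reach $L_2$. Isolating blocks in the neck go back to Conley \cite{Con}, and Moeckel \cite{Moe} used them away from the equilibrium. Computer-assisted results for particular mass ratios include \cite{CR,WZ}. Homoclinic orbits for small $\mu$ were found by McGehee \cite{McG} and by Llibre, Mart\'inez and Sim\'o \cite{LMS}.

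\subsection{The regularized components and the Lyapunov orbit}
Put $\eta=(\mu/3)^{1/3}$. For $L_1<E<L_2$, the bounded regularized component $\M_{\mu,E}$ of $H_\mu^{-1}(E)$ is diffeomorphic to $\RP^3\#\RP^3$. A dividing sphere $\mathcal S_1$ in the first neck cuts it into the Earth chamber and the Moon chamber. Slightly above $L_2$, we let $\M_{\mu,E}$ be the compact region bounded by a dividing sphere $\mathcal S_2$ in the second neck.

The \emph{outer ray} of a primary is the closed half-line of the $q_1$-axis that starts at this primary and points away from the other one. We write $\rho$ for the rotation number of a contractible periodic orbit in a global frame. Thus $\CZ\ge3$ if and only if $\rho>1$.

\begin{thm}\label{thm:A}
Let $0<\mu\le1/80$. The Lyapunov family at the first Lagrange point extends to every energy $L_1<E\le L_2$, and slightly beyond, as a positive hyperbolic orbit $P_{1,2}$ with $\rho=1$. It is the only periodic orbit in $\M_{\mu,E}$ that meets neither outer ray.
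\end{thm}

\subsection{Finite energy foliations through $L_1$ and $L_2$}
We use the terminology of \cite{LS25,LS}, recalled in Section~\ref{sec:crit}.

\begin{thm}\label{thm:B}
Let $0<\mu\le1/80$ and $L_1<E<L_2$. Then $\M_{\mu,E}$ carries a $3-2-3$ finite energy foliation, with binding formed by $P_{1,2}$ and two retrograde orbits $P_3^e,P_3^m$. In each chamber there are infinitely many periodic orbits and infinitely many homoclinic orbits to $P_{1,2}$. Unless the stable and unstable branches of $P_{1,2}$ in a chamber coincide, that chamber contains infinitely many transverse homoclinic orbits and an invariant set of positive topological entropy.
\end{thm}

\begin{thm}\label{thm:C}
There is $\epsilon_0>0$ with the following property. Let $0<\mu\le1/80$ and $L_2<E<L_2+\epsilon_0\eta^2$. Then $\M_{\mu,E}$ carries a $3-2-3-2$ finite energy foliation, with binding formed by $P_3^e$, $P_3^m$, $P_{1,2}$ and the Lyapunov orbit $P_{2,2}$ of the second neck. The action of $P_{1,2}$ exceeds that of $P_{2,2}$, and the dynamical assertions of Theorem~\ref{thm:B} remain true. Moreover, $P_{2,2}$ has infinitely many homoclinic orbits in $\M_{\mu,E}$. If one heteroclinic orbit in $\M_{\mu,E}$ joins the two Lyapunov orbits, then infinitely many transverse ones join them in each direction.
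\end{thm}

One expects Theorem~\ref{thm:B} to hold for every $\mu\le\frac12$. We do not prove this. The bound $1/80$ enters through the numerical inequalities of Sections~\ref{sec:neck} and~\ref{sec:link}. The constant $\epsilon_0$ is not explicit.

\subsection{Idea of the proof}
The criterion of \cite{LS25} asks us to exclude interior orbits that have $\rho=1$ and are unlinked from the retrograde orbit. In \cite{LS} this is done by bounding all indices from below. We mostly estimate linking numbers instead.

We first treat orbits that avoid the outer rays. A monotone momentum confines them to the neck. It is a variant, in elliptic coordinates, of a function used by Birkhoff \cite{Bir}. In the neck an invariant cone field gives hyperbolicity, and uniqueness follows by continuation in the energy.

We next treat orbits that meet an outer ray. Near the Moon, the retrograde orbit defines two functions whose joint winding is the linking number. An unlinked orbit is then excluded by sliding a family of curves, as one does with convex curves for geodesic flows. Near the Earth, we use a phase from McGehee's coordinates \cite{McG}.

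Finally, we construct a contact form by averaging and make the dividing hemispheres holomorphic. Neither step requires a small neck.

\section{A criterion for finite energy foliations}\label{sec:crit}
Let $\M$ be $\RP^3$ with $l\in\{1,2\}$ open balls removed. Let $\alpha$ be the restriction of a contact form defining the standard tight structure, and let $J$ be an adapted almost complex structure on $\R\times\M$. The following is a special case of \cite[Theorem~1.3]{LS25}; see also \cite[Section~2]{LS}.

\begin{thm}\label{thm:crit}
Assume the following.
\begin{enumerate}
\item The interior contains a $2$-unknotted orbit $P_3$ with self-linking number $-\frac12$ and $\rho(P_3^2)>1$. It has an interior $2$-disk whose characteristic foliation has a single singularity, which is positive and nicely elliptic.
\item Each boundary sphere contains a hyperbolic orbit with $\rho=1$. Its hemispheres are crossed by the flow in opposite directions, and are projections of nicely embedded finite energy planes asymptotic to this orbit from opposite directions.
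\item No contractible periodic orbit $P'$ in the interior of $\M\setminus P_3$ has $\rho(P')=1$ and $\lk(P',P_3^2)=0$.
\end{enumerate}
Then, after a perturbation of $J$ away from $\partial\M$, there is a finite energy foliation by planes and cylinders whose binding consists of $P_3$ and the boundary orbits.
\end{thm}

This is called a $2-3$ foliation if $l=1$ and a $2-3-2$ foliation if $l=2$. Gluing two of them along $\mathcal S_1$ gives the foliations in our theorems.

We also use the Morse index theorem \cite{Dui,MP}. For a contractible orbit of a planar system with Lagrangian $\frac12|\dot z|^2+A(z)\cdot\dot z+U(z)$, the index $\CZ$ equals the Morse index of the free-period action functional. Hence a three-dimensional negative space of variations gives $\rho>1$.

\section{The planar circular restricted three-body problem}\label{sec:pcr}
Throughout, $0<\mu\le1/80$, so that $\eta<0.161$. The equation of motion is $\ddot q+2i\dot q=\nabla\Omega$. It is reversed by the involution $\mathcal R$ induced by $q\mapsto\bar q$. Let
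\[
\phi(r)=\frac{(1-r)^2(2+r)}{2r},\qquad k=-E-m-\tfrac12m^2,\qquad c=k-\tfrac32\mu .
\]
The speed $V=|\dot q|$ satisfies
\begin{equation}\label{eq:speed}
V^2=2m\phi(r_1)+2\mu\phi(r_2)-2c=2m\phi(r_1)+\frac{2\mu}{r_2}+\mu r_2^2-2k.
\end{equation}
When we study one primary, we move it to $0$ and the other one to $1$, and write $q=re^{i\theta}$. With $T=|q-1|^{-1}-1-q_1$ and $k'=k+\frac32-3\mu$, we have
\begin{equation}\label{eq:centered}
\tfrac12V^2=\frac\mu r+\frac{r^2}2+mT-k\quad\text{(Moon)},\qquad
\tfrac12V^2=\frac m r+\frac{r^2}2+\mu T-k'\quad\text{(Earth)}.
\end{equation}

\subsection{The Hill region}
Let $d$ be the distance from the Moon to the second Lagrange point $l_2$.

\begin{lem}\label{lem:hill}
For $L_1<E\le L_2$ we have $\eta<d<1.1\eta$ and
\begin{equation}\label{eq:k}
4.32\eta^2<k<4.7\eta^2.
\end{equation}
The bounded Hill region lies in $\{r_2\le d\}\cup\{r_1<1\}$. Apart from $l_2$, it meets the circle $r_2=d$ only where $\cos\theta>0.3$. It meets the circle $r_1=1$ only where $r_2<0.7\eta$. On it,
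\begin{gather}
V^2\le2\phi(r_1)\quad\text{if }r_2\ge0.7\eta,\qquad
1-r_1\ge1.13\eta\quad\text{if }r_2\ge2\eta,\ r_1\ge0.6,\label{eq:earthspeed}\\
S:=m r_1^{-3}+\mu r_2^{-3}>1.\label{eq:S}
\end{gather}
\end{lem}
\begin{proof}
On the Moon's outer ray, $\frac12V^2+k=\mu/r+\frac12r^2+mr^2/(1+r)$. This function is convex, decreasing at $\eta$ and increasing at $1.1\eta$. Its minimum exceeds $\eta^2\min_x(3/x+1.338x^2)>4.33\eta^2$. This gives the lower bound for $k$. The upper bound follows from $V^2>0$ at the point between the primaries with $r_2=\eta$.

On $r_2=d$, the function $T$ is convex in $\cos\theta$, positive at $-1$ and negative at $0.3$. This gives the statement about that circle.

The sum of the last three terms in \eqref{eq:speed} is convex in $r_2$. It is negative on $[0.7\eta,2]$ and at most $-5.59\eta^2$ on $[2\eta,2]$. This gives the statement about $r_1=1$, and hence the inclusion. It also gives \eqref{eq:earthspeed}, since $2\phi(r)\le4.34(1-r)^2$ for $r\ge0.6$.

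Finally, $\mu r_2^{-3}>2$ if $r_2\le d$. If $r_1<1$ and $r_2\le2\eta$, then $S\ge m+\frac38$. If $r_2\ge2\eta$, then $r_1^3<m$ by \eqref{eq:earthspeed}.
\end{proof}

These bounds persist slightly above $L_2$, apart from a small neighborhood of $l_2$, where \eqref{eq:S} still holds.

\subsection{Elliptic regularization}
Write $q=\frac12-\mu+\frac12\sin(s+iw)$ and divide the time differential by $r_1r_2$. Set
\[
\sigma=\cosh w=r_1+r_2,\quad \tau=\sin s=r_1-r_2,\quad C=\cos^2s,\quad t=\sinh^2w,\quad \nu=1-2\mu.
\]
The outer rays are $s=\pm\pi/2$. With $p=\dot s$ and $v=\dot w$, the equations become
\begin{equation}\label{eq:ell}
\dot p=U_s+Bv,\qquad \dot v=U_w-Bp,\qquad p^2+v^2=2U,
\end{equation}
where $B=B_1+B_2$, $B_1=C/2$, $B_2=t/2$, and
\[
U=\frac{\sigma-\nu\tau}2+\frac{\sigma^4-\tau^4}{32}+\frac{\nu\sigma\tau(\sigma^2-\tau^2)}{16}-\frac{2c+3}8(\sigma^2-\tau^2).
\]
Note that $U_{\sigma\tau}=\frac3{16}\nu(C+t)\ge0$ and $U_{\sigma\sigma\sigma}>0$. Also $U_\sigma<0$ at $\sigma=1$. So for fixed $s$ the bounded Hill region is an interval in $w$, on which $U$ decreases with $|w|$.

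On $|s|<\pi/2$ define $\ell$ by $d\ell=B_1\,ds$, and put $K=U_{\ell\ell}$. Differentiation gives
\begin{equation}\label{eq:K}
C^2K=4(CU_{\tau\tau}+\tau U_\tau)=2c+3-\tfrac32\tau^2+\tau^4-\tfrac{\nu\tau}4\big(8+\sigma(6-3\tau^2-\sigma^2)\big).
\end{equation}
For $\tau\ge0$ it follows that
\begin{equation}\label{eq:Klow}
K(s,0)\ge\frac{27}{16}+\frac{2c}{C^2},\qquad K(s,w)\ge K(s,0)-\min\Big\{\frac{3t}{8C},\frac3{16}\Big\}.
\end{equation}
Indeed, at $\sigma=\nu=1$ the right side of \eqref{eq:K} is $2c+\frac14(1-\tau)^2(12+11\tau+4\tau^2)$. Moreover, $\sigma(6-3\tau^2-\sigma^2)$ exceeds its value at $\sigma=1$ by at most $\min\{\frac32Ct,\frac34C^2\}$.

For $\tau\le0$, \eqref{eq:K} is concave in $\sigma$. Evaluating it at $\sigma=1$ and $\sigma=2-\tau$ gives $K>2$ when $r_1\le1$. Thus $K\ge\frac32$ on the bounded Hill region.

\section{The first neck}\label{sec:neck}
This section uses only \eqref{eq:k} and the description of the Hill region, so it also applies slightly above $L_2$. Let $\xi=(1-\tau)/(2\eta)$. On the segment between the primaries, $\xi=r_2/\eta$. The \emph{neck} is $I=\{0.7\le\xi\le1.2\}$. We also use $I'=\{0.62\le\xi\le\frac43\}$ and call the two components of $I'\setminus I$ the \emph{layers}. By Lemma~\ref{lem:hill}, $r_1<1$ on $\{\xi\ge0.7\}$.

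\subsection{Estimates in the neck}
Let $F(s)=\sqrt{2U(s,0)}$. Then $F^2=\frac12C\eta^2G$, where
\[
G(\xi)=\frac3\xi+\xi^2\Big(\frac12+\frac m{1-\eta\xi}\Big)-\frac k{\eta^2},\qquad
F_\ell=-\frac1{\sqrt{8G}}\Big(G'+\frac{\tau G}{\xi(1-\eta\xi)}\Big).
\]
At $\xi=0.7$ we have $G\le0.763$ and $G'\le-3.74$, so $F_\ell>1.07$. At $\xi=1.2$, put $y=m/(1-\eta\xi)\in[1,1.24]$. Then $G\le1.44y-1.1$ and $G'\ge2.4y-0.884$. Hence $-F_\ell\ge(2.299G+0.949)/\sqrt{8G}>1.04$. Since $FF_{\ell\ell}=K-F_\ell^2$ and $K\ge\frac32$, we obtain
\begin{equation}\label{eq:Fl}
F_\ell>1.04\quad\text{for }\xi\le0.7,\qquad F_\ell<-1.04\quad\text{for }\xi\ge1.2.
\end{equation}

Put $u=-U_\sigma$, and let $b$ and $b_1$ be the values of $u$ and $u_\sigma$ at $w=0$. On $I'$,
\[
b\ge\tfrac c2+\tfrac1{16}(1-\tau)^2(2+\tau),\qquad
\tfrac3{16}C\le b_1-b=\tfrac14-\tfrac{\nu\tau(3+\tau^2)}{16}\le\tfrac34\eta\xi+\tfrac\mu2.
\]
By \eqref{eq:k}, $2c\ge8.64\eta^2-9\eta^3$, and so $2c/C^2\ge0.54/\xi^2$ on $I'$. Therefore
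\begin{equation}\label{eq:b}
K(s,0)\ge\frac{27}{16}+\frac{0.54}{\xi^2},\qquad
\frac b{B_1^2}\ge\frac3{16}+\frac{0.54}{\xi^2},\qquad
\frac b{\eta^2}\ge1.79+0.64\xi^2.
\end{equation}
Define
\[
\lambda=\frac{F^2}{bC}=\frac{\eta^2G}{2b},\qquad \kappa=\frac{3\sqrt C\,F}{16b}\le\frac{3\xi\eta^2\sqrt{2G}}{8b}.
\]
The convexity of $G$ and \eqref{eq:b} give these upper bounds:
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
\xi&G&\lambda&\kappa\\\hline
[0.62,0.7]&1.14&0.28&\\
{}[0.7,1.2]&0.77&0.184&0.207\\
{}[1.2,4/3]&1.09&0.202&0.253
\end{array}
\end{equation}

We have $\sigma u_\sigma-u\ge\frac3{16}C-\frac9{16}\sigma t$, so $u/\sigma$ increases for $t\le0.3C$. Since $2(U(s,0)-U)=\int_0^t(u/\sigma)\,dt$, the Hill region over $I'$ satisfies $t\le\lambda C$. Define $Z\ge0$ by $Z^2=F^2-p^2$. Then
\begin{equation}\label{eq:ZN}
v^2+bt\le Z^2\le N:=v^2+ut/\sigma .
\end{equation}

Put $\Delta=U_s(s,w)-U_s(s,0)$. The formula for $U_{\sigma\tau}$ gives $0\le\Delta\le\frac3{32}C^{3/2}t(1+\frac\lambda2)$. With $y=bt/Z^2\le1$, we get
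\[
B|v|\le B_1Z(1+\lambda y)\sqrt{1-y}\le B_1Z\big(1-(\tfrac12-\lambda)y\big),\qquad \Delta\le B_1Z\kappa(1+\tfrac\lambda2)y.
\]
By \eqref{eq:table}, $\lambda+\kappa(1+\frac\lambda2)<\frac12$ for $\xi\ge0.7$. Hence, on $I'$,
\begin{equation}\label{eq:force}
B|v|\le B_1Z,\qquad\text{and}\qquad B|v|+\Delta\le B_1Z\ \text{ if }\xi\ge0.7.
\end{equation}
Along an orbit,
\begin{equation}\label{eq:Zdot}
\dot p=B_1FF_\ell+\Delta+Bv,\qquad Z\dot Z=-p(\Delta+Bv).
\end{equation}
By \eqref{eq:Fl} and \eqref{eq:force}, at a point of a closed layer with $p=0$, the acceleration $\dot p$ points strictly away from $I$. In particular, the part of the level over $I$ is an isolating block. Let $\Lambda_E$ be the union of the complete orbits in it.

\begin{lem}\label{lem:apriori}
On $\Lambda_E$ we have $\sqrt{17/16}\,|p|+|FF_\ell|\le Z$. In particular, $Z>0$.
\end{lem}
\begin{proof}
Start at a point with $p\ne0$. Follow the orbit forward or backward, in the direction in which $F$ increases, until $p$ vanishes, possibly in the limit. Let $D$ be the change of $|\ell|$-length along this arc. By \eqref{eq:force} and \eqref{eq:Zdot}, $|dZ/d\ell|\le1$. At the end of the arc $F=Z$. Since $K(s,0)\ge\frac{33}{16}$ on $I$,
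\[
(Z+D)^2\ge F^2+2|FF_\ell|D+\tfrac{33}{16}D^2.
\]
So $p^2\le2(Z-|FF_\ell|)D-\frac{17}{16}D^2$, which implies the claim. Points with $p=0$ follow by continuity, or from \eqref{eq:Zdot} if $p\equiv0$.
\end{proof}

\subsection{Hyperbolicity}
\begin{prop}\label{prop:hyp}
The set $\Lambda_E$ is uniformly hyperbolic.
\end{prop}
\begin{proof}
Write tangent vectors as $Y=(Y_1,Y_2,Y_3,Y_4)$ in the coordinates $(s,w,p,v)$. The symplectic form is $\omega=dp\wedge ds+dv\wedge dw+B\,ds\wedge dw$. Let $A$ be the linearization of \eqref{eq:ell}. For a vector field $Y$ along an orbit, put $Q(Y)=\omega(Y,AY-\dot Y)$. Then
\begin{align*}
Q(Y)={}&Y_3^2+Y_4^2-(U_{ss}+B_sv)Y_1^2-(U_{ww}-B_wp)Y_2^2\\
&-(2U_{sw}+B_wv-B_sp)Y_1Y_2-\omega(Y,\dot Y).
\end{align*}
We find fields $Y^\pm$ tangent to the level with $\omega(Y^+,Y^-)>0$ and $Q(Y^+)>0>Q(Y^-)$. Modulo the flow direction, they form a frame in which both off-diagonal entries of the linearized equation are positive. After normalizing the area of the frame, the product of the two coordinates has positive definite derivative. This proves hyperbolicity.

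Let $\gamma=\tanh w$, $N_+=N-\frac14v^2$, $N_-=N+B_2p\gamma$ and $\beta=(U_s+B_1v)/N_-$. Take
\[
Y^+=(0,-p\gamma,N_+,-\tfrac34pv),\qquad Y^-=(1,\beta\gamma,B_2\beta\gamma,\beta v-B_1).
\]
Set $x=1-v^2/N$, $\hat p=|p|/\sqrt N$, $\varpi=\sqrt{17/16}\,\hat p$ and $\hat U=FF_\ell/\sqrt N$. Lemma~\ref{lem:apriori} gives $\varpi+|\hat U|\le1$. Also $b\gamma^2\le xN$, so \eqref{eq:b} gives
\[
B_1|\gamma|\le\tfrac43\sqrt{xN},\qquad B_2|p\gamma|\le\tfrac14\hat pN.
\]
By \eqref{eq:force}, $|\beta|\le\frac43B_1(1+|\hat U|)/\sqrt N$. Hence $|\beta pv\gamma|\le\frac89N$, and
\[
\omega(Y^+,Y^-)=N_++B_2p\gamma+\tfrac14\beta pv\gamma\ge(\tfrac34-\tfrac14-\tfrac29)N>0.
\]

Using $-U_{ww}=\sigma u+tu_\sigma$ and $u_\sigma\ge0$, we find
\[
Q(Y^+)\ge N_+^2+p^2\big(-\tfrac3{16}v^2+\tfrac14xN-|\tfrac34B-t|\,|p\gamma|\big).
\]
Here $|\frac34B-t|\le\frac34B_1$ and $\hat p\le1$. If the bracket is negative, then
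\[
Q(Y^+)\ge\big(\tfrac38+\tfrac{13}{16}x-\sqrt x\big)N^2>0.
\]
If it is not, positivity is clear.

For $Y^-$, substitute $B_1v=\beta N_--U_s$. This gives
\begin{gather*}
Q(Y^-)=-(K-1)B_1^2+2\beta L-\beta^2\mathcal H,\\
L=U_s-\gamma U_{sw}+N_-\tan s,\qquad
\mathcal H=2N+Bp\gamma-\gamma^2(v^2+tu_\sigma+\tfrac14t^2).
\end{gather*}
It suffices to show $L^2<(K-1)B_1^2\mathcal H$. On $I$,
\[
\frac{tb_1}b\le\frac{0.385}{\hat b}\Big(0.624+\frac{3\xi^2+0.16\xi}{\hat b}\Big)\le\frac13,\qquad\text{where }\hat b=1.79+0.64\xi^2.
\]
Since $u_\sigma+t/4\le b_1$, it follows that $\mathcal H\ge\frac53N-B|p\gamma|$. It also follows that $N\le\frac76Z^2$.

Write $L/(B_1\sqrt N)=\hat U-e_1+e_2$, with
\[
0\le e_1=\frac{\gamma U_{sw}-\Delta}{B_1\sqrt N}\le\kappa(1+2\lambda),\qquad
0\le e_2=\frac{2\tau N_-}{C^{3/2}\sqrt N}\le\frac{\sqrt{G/8}}\xi\cdot\frac{1+\hat p/4}{\sqrt{6/7+\hat p^2}}\le\frac{0.35}\xi.
\]

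Suppose $\xi\ge1$. Then $\hat U\le0$, $\lambda\le0.1585$ and $e_1\le0.28$. Also $K-1\ge1$ by \eqref{eq:Klow}, and $\mathcal H\ge(\frac53-1.5\varpi)N$. We need
\[
\max\{1.28-\varpi,\ 0.35\}^2<\tfrac53-1.5\varpi.
\]
Suppose $\xi\le1$. Then $e_1\le0.29$, $K-1\ge0.61+0.54/\xi^2$ and $\mathcal H\ge(\frac53-1.35\varpi)N$. We need
\[
(1-\varpi+0.35/\xi)^2<(0.61+0.54/\xi^2)(\tfrac53-1.35\varpi).
\]
Both inequalities hold at $\varpi=0$ and $\varpi=1$. By convexity they hold on $[0,1]$.
\end{proof}

\subsection{Orbits that avoid the outer rays}
\begin{prop}\label{prop:avoid}
A periodic orbit contained in $|s|<\pi/2$ lies in $\Lambda_E$.
\end{prop}
\begin{proof}
Let $\Pi=p-\int_0^wB_2\,dw$. Then $\dot\Pi=B_1(U_\ell+v)$. We claim that $\dot\Pi>0$ for $\xi\le0.7$ and $\dot\Pi<0$ for $\xi\ge1.2$.

For $\xi\le0.7$, we have $U_\ell(s,w)\ge U_\ell(s,0)>F\ge|v|$. For $\xi\ge1.2$, take the maximal segment of the Hill region, with $w$ fixed, through the given point. Its right endpoint lies on $\xi=1.2$ or on $U=0$. There $U_\ell<-\sqrt{2U}$, by \eqref{eq:force} in the first case and by strict convexity in $\ell$ in the second. This inequality persists to the left because $(U_\ell^2-2U)_\ell=2U_\ell(K-1)$. The claim follows.

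Suppose that the orbit leaves $I$ on one side. The extremum of $s$ on that side cannot lie in the layer, so it lies outside $I'$. There $p=0$. Since $\mathcal R$ changes the sign of $\Pi$, we may assume that $|\Pi|$ increases from then on, until the orbit returns to $I$. It must return, because it is periodic.

Consider its passage through the layer that ends at this return. On this passage $p\ne0$, and $p$ and $\Pi$ have opposite signs. Let $F_1,Z_1$ be the values at the outer edge of the layer. There
\[
|p|\le\Big|\int_0^wB_2\Big|\le\frac{t^{3/2}}6\le\frac{\lambda B_1}{3\sqrt b}F_1\le0.089F_1,
\]
by \eqref{eq:b} at $\xi=0.62$ and $\xi=\frac43$. So $F_1-Z_1<0.004F_1$.

We have $|d\ell|=\eta\sqrt C\,|d\xi|$, so by \eqref{eq:table} the layer has $\ell$-width $D>0.105F_1$. Across it, $Z$ drops by at most $D$, by \eqref{eq:force}, and $F$ drops by at least $1.04D$. Hence $F<Z$ at the inner edge, which is impossible.
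\end{proof}

\section{Linking and index estimates}\label{sec:link}
We now consider orbits that meet an outer ray. The notation in each subsection is local to it. The double cover of a chamber is $S^3$ minus some balls, and linking numbers are computed there.

\subsection{The Moon side}\label{sec:moon}
Assume $L_1<E\le L_2$. Put $R=\mu/k$ and $\epsilon=\mu k^{-3/2}$. By \eqref{eq:k},
\[
R<0.112,\qquad 0.2944<\epsilon<0.3342.
\]
Use Levi-Civita coordinates $q=Rz^2$, $z=x+iy$, and write $\varsigma=x^2$, $t=y^2$, $r=\varsigma+t$. The outer ray is $x=0$. After a time change, $p=\dot x$ and $v=\dot y$ satisfy
\begin{equation}\label{eq:LC}
\dot p=-8ax+Bv,\qquad \dot v=-8by-Bp,\qquad p^2+v^2=8u,
\end{equation}
where
\[
B=8\epsilon r,\qquad u=1-r+\epsilon^2r\big(\tfrac12r^2+mR^{-2}T\big)\ge1-r,\qquad a=-u_\varsigma,\qquad b=-u_t.
\]
We work in the zone $|x|\le x_c:=\sqrt{0.9}$. There $\xi<0.63$.

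\begin{lem}\label{lem:pot}
On the bounded Hill region in the zone, except at $l_2$,
\begin{gather}
-6.2\epsilon^2r\le u_{\varsigma t}\le0,\qquad u_{\varsigma\varsigma}\le10.5\epsilon^2\varsigma,\label{eq:u1}\\
1-5\epsilon^2\varsigma^2\le a\le1-\epsilon^2(3.3\varsigma^2-11.4t^2),\qquad b\ge1-4.5\epsilon^2t^2,\label{eq:u2}\\
b>0,\qquad t(b^2-2uu_{tt})+ub>0,\qquad b^2>8\epsilon^2tu.\label{eq:u3}
\end{gather}
\end{lem}
\begin{proof}
We have $r_1^2=1+2R(t-\varsigma)+R^2r^2$. With $n=1+Rr$ and $e=4R\varsigma<0.41$, differentiation gives
\begin{gather*}
u_{\varsigma t}=3\epsilon^2r\big(1-2m(1+Rt-R\varsigma)r_1^{-5}\big),\\
u_{ttt}=\epsilon^2\big(3+mr_1^{-7}(6n^3-12en^2+9en-3e^2)\big)>0,\\
u_{\varsigma\varsigma}\le\epsilon^2\big(3r+2mR^{-1}(r_1^{-3}-1)\big),\qquad
u_{tt}\ge\epsilon^2\big(3r-2mR^{-1}(r_1^{-3}-1)\big).
\end{gather*}
At $Rr=d$ we have $\cos\theta<0.3$, so $u\le0$ by Lemma~\ref{lem:hill}. Since $u_{ttt}>0$, the bounded Hill region meets each line $x=\mathrm{const}$ in an interval, on which $Rr\le d<0.178$. On this interval $r_1\ge1+R(t-\varsigma)>0.899$ and $r_1^5\le2m(1+Rt-R\varsigma)$. This gives the bounds for $u_{\varsigma t}$. The bound for $u_{\varsigma\varsigma}$, with $r_1$ replaced by $1+R(t-\varsigma)$, decreases in $t$. Its value at $t=0$ completes \eqref{eq:u1}.

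On the axes,
\[
u(\varsigma,0)=1-\varsigma+\epsilon^2\varsigma^3\Big(\frac12+\frac m{1-R\varsigma}\Big),\qquad
u(0,t)=1-t+\epsilon^2t^3\Big(\frac12+\frac m{1+Rt}\Big).
\]
So $4.46\epsilon^2\varsigma^2\le1-a(\varsigma,0)\le5\epsilon^2\varsigma^2$. Integrating the bounds for $u_{\varsigma t}$, and using $6.2\varsigma t\le1.16\varsigma^2+8.3t^2$, gives \eqref{eq:u2}.

The function $u_t$ is convex in $t$ and is at most $-1$ at $t=0$. Hence $b>0$ up to the first zero of $u$, except at $l_2$. The function $b^2-2uu_{tt}$ has $t$-derivative $-2uu_{ttt}\le0$ and is nonnegative where $u=0$. So it is nonnegative, which gives the second inequality of \eqref{eq:u3}.

It follows that $b^2/2u$ increases in $t$, and so $b^2/2u\ge\max\{\frac12,u_{tt}\}$. For $t\le1.1$, we have $4\epsilon^2t<\frac12$. For $t>1.1$, we have $u_{tt}\ge\epsilon^2(3r+4(t-\varsigma))>4\epsilon^2t$.
\end{proof}

We record that $a>0.547$, $u\le u(\varsigma,0)\le1-0.85\varsigma$ and $u(0.9,0)<0.2313$.

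\begin{lem}\label{lem:retro}
There is a retrograde orbit $P_3^m$ in $|x|<x_c$. Its lift is a clockwise oval, symmetric in both axes. Along it $p=p_*(y)$ and $v=v_*(x)$, where $p_*$ and $-v_*$ are smooth, odd and strictly increasing. Moreover, $p_*(y)\le6.2y$ for $y\ge0$.
\end{lem}
\begin{proof}
We use Birkhoff's shooting method. For $0<x_0\le x_c$, follow the orbit through $(x_0,0)$ with $p=0$, $v<0$ backward, until $x=0$ or $v=0$. On this arc $p>0$, and
\begin{equation}\label{eq:ratios}
\frac{dp}{dy}=B+\frac{8ax}{|v|},\qquad \frac{d|v|}{dx}=B+\frac{8by}p.
\end{equation}
Both stopping events are transverse. Since $p\ge\frac83\epsilon y^3$, the event $x=0$ comes first when $x_0$ is small.

Suppose that the arc reaches $x=0$. Put $X=\max\{6.2,\sup p/y\}$ and $Y=\inf|v|/x$. At a point where $Y$ is attained, possibly as a limit at an endpoint,
\[
Y\ge\frac{d|v|}{dx}\ge\frac8X+8\epsilon r\Big(1-\frac{4.5\epsilon r}X\Big).
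\]
The right side increases for $r<2$. If $Y\le X$, then $8(1-r)\le8u\le X^2r$ at this point, so $r\ge8/(8+X^2)$. In either case,
\begin{equation}\label{eq:Y}
Y\ge\frac8X+\frac{60.8\,\epsilon}{8+X^2}=:\frac8Q.
\end{equation}
For $X\ge6.2$, this gives $Q\le X$, $X-Q>4.69\epsilon$ and $\epsilon Q>1.36$.

If $X=\sup p/y$, then at a point where it is attained we have $X\le dp/dy\le8\epsilon r+Qa$ and $t\le8u/X^2$. By \eqref{eq:u2} and $u\le1-0.85\varsigma$,
\[
\frac{X-Q}\epsilon\le8\varsigma+8t-3.3\epsilon Q\varsigma^2+11.4\epsilon Qt^2\le8\varsigma-4.48\varsigma^2+1.67u+1.03u^2<4.3.
\]
This is a contradiction. So $\sup p/y<6.2$, and $Y>1.67$ by \eqref{eq:Y}.

For $x_0=x_c$, the initial value of $|v|/x$ is less than $1.44$. So this arc does not reach $x=0$. Hence the two events coincide for some $x_0<x_c$. Reflection in the two axes closes that arc. Smoothness at the ends follows from the symmetry.
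\end{proof}

Extend $p_*$ and $v_*$ to odd monotone functions on $\R$, and put
\[
f=v-v_*(x),\qquad g=p-p_*(y).
\]
We choose $v_*$ so that $f$ has the sign of $x$ whenever $|x|>x_0$. This is possible because $a>0$. The common zero set of $f$ and $g$ in the lifted chamber is the lift of $P_3^m$. By \eqref{eq:ratios}, $df$ and $dg$ are independent there on the energy level. So the linking number with $P_3^m$ is, up to sign, the winding number of $(g,f)$. The reversal $(x,y,p,v)\mapsto(x,-y,-p,v)$ preserves $f$ and changes the sign of $g$.

Given $(x,v)$ in the zone, there is a unique $y\ge0$ on the energy level with $g=0$. Let $\Sigma(x,v)$ be the value of $B+8by/p$ at this point. The defining equation is smooth and monotone in $y^2$, so $\Sigma$ is smooth.

\begin{lem}\label{lem:signs}
In the zone, $\dot v+\Sigma p$ has the sign of $g$. If $g=0$ and $f>0$, then $\dot g<0$.
\end{lem}
\begin{proof}
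Fix $(x,v)$ and consider the oval $p^2=8u-v^2$ in the $(y,p)$-plane. In the quadrant $y,p>0$, the function $8\epsilon y^2+8by/p$ has positive derivative in $y$, by the second inequality of \eqref{eq:u3}. Let $\Sigma_0>0$ be its value where $g=0$. Then
\[
\dot v+\Sigma p=-8by-8\epsilon y^2p+\Sigma_0p.
\]
This has the sign of $g$ in that quadrant. For $y\ge0\ge p$ it is negative, by the last inequality of \eqref{eq:u3}, and there $g<0$. The other two quadrants follow by reversal.

Next fix $y$ and $p=p_*(y)$. On the curve $v^2=8u-p^2$, $x\ge0$, let $\Sigma'=8\epsilon x^2+8ax/|v|$. Then
\[
|v|\,\partial_x\Sigma'=8a-16\varsigma u_{\varsigma\varsigma}+\frac{64a^2\varsigma}{v^2}+16\epsilon x|v|\ge8\big(a-21\epsilon^2\varsigma^2+6(a\epsilon\varsigma)^{2/3}\big)>0.
\]
Here we used the inequality of arithmetic and geometric means, and then $1+4e^{2/3}>26e^2$ for $e=\epsilon\varsigma\le0.301$.

Let $\Sigma_0'>0$ be the value of $\Sigma'$ at the point of $P_3^m$, with abscissa $x_*\ge0$. By \eqref{eq:ratios},
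\[
\dot g=-8ax+(8\epsilon x^2-\Sigma_0')v.
\]
The part of the full curve where $f>0$ consists of three arcs. On $\{x>x_*,v<0\}$ and on $\{-x_*<x<0,v>0\}$, we have $\dot g<0$ by the monotonicity of $\Sigma'$. On $\{x\ge0,v\ge0\}$, we have $\dot g<0$ because $8\epsilon^2\varsigma u<0.24<a^2$.
\end{proof}

\begin{lem}\label{lem:confine}
Suppose that $f>0$ along an orbit, and that $x=0$ and $g\le0$ at time zero. Then $g<0$ and $|x|<x_c$ at all positive times.
\end{lem}
\begin{proof}
Since $f>0$, we have $x>-x_0$. By Lemma~\ref{lem:signs}, $g<0$ as long as $x\le x_c$. Suppose that the orbit reaches $x_c$. Consider the last arc before the first arrival on which $x>0$ and $p>0$. On it $0<p\le6.2y$, and so $\dot v<0$. It starts either at $x=0$, or at a point with $p=0$ and $\dot p\ge0$. In both cases the initial value $v_0$ of $v$ is positive.

Let
\[
\mathcal E=4u(\varsigma,0)-\tfrac12p^2=\tfrac12v^2+\mathcal V,\qquad \mathcal V=4\big(u(\varsigma,0)-u\big)\ge4\big(1-u(0,t)\big).
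\]
By \eqref{eq:u1}, $d\mathcal E/dx\ge-Bv$. At the end of the arc $\mathcal E<0.926$. Since $\mathcal E$ increases once $v\le0$, we have $\mathcal V<0.926$ at the maximum of $y$. Hence $t\le0.24$ on the arc.It follows that $\mathcal V\ge3.96t$, $8\epsilon t\le0.642$, $B\le3.05$, and
\[
dv/dx\le-B-1.25.
\]

Suppose the arc starts at $x=0$. There $\mathcal E+\frac12p^2=4$ and $\frac12p^2\le4.86\mathcal V$, so $\mathcal E\ge0.682+0.414v_0^2$. Put $\beta=\frac83\epsilon x_c^3<2.277\epsilon$. Then
\[
\int8\epsilon t\,v\,dx\le\frac{0.642}{1.892}\cdot\frac{v_0^2}2,\qquad
\int8\epsilon x^2v\,dx\le\beta v_0-\tfrac12\beta^2-2.025\epsilon.
\]
So at the end of the arc
\[
\mathcal E\ge0.682+0.244v_0^2-\beta v_0+\tfrac12\beta^2+2.025\epsilon\ge0.682+2.025\epsilon-2.73\epsilon^2>1.
\]

Suppose the arc starts with $p=0$. There $\dot p\ge0$ gives
\[
\varsigma a^2\le8\epsilon^2r^2u\le8\epsilon^2r^2(1-r+0.184r^3)<0.171.
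\]
By \eqref{eq:u2}, this forces $\varsigma<0.18$. So initially $\mathcal E>3.28$. The total loss is at most $\frac{3.05}{4.3}\cdot\frac12v_0^2$, and $\frac12v_0^2$ is at most the initial value of $\mathcal E$. So at the end $\mathcal E>0.29\cdot3.28>0.95$.

Both cases contradict $\mathcal E<0.926$.
\end{proof}

\begin{prop}\label{prop:moon}
A contractible periodic orbit in the Moon chamber that meets the outer ray either covers $P_3^m$ or has nonzero linking number with it.
\end{prop}
\begin{proof}
On $f=0$ we have $\Sigma=-v_*'(x)$. So $\dot f$ has the sign of $g$ there, by Lemma~\ref{lem:signs}. Thus $(g,f)$ crosses the $g$-axis in only one sense of rotation. If the linking number is zero, $f$ never vanishes, and we choose the lift with $f>0$.

After applying the reversal, we may assume that $g\le0$ at a point with $x=0$. By Lemma~\ref{lem:confine} and periodicity, the whole orbit lies in the zone and has $g<0$.

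Extend $\Sigma$ to a bounded Lipschitz function on the $(x,v)$-plane. The solutions of $dv/dx=-\Sigma$ foliate this plane. The highest leaf that meets the projected orbit touches it. At a touching point $\dot v+\Sigma p=0$, which contradicts Lemma~\ref{lem:signs}.
\end{proof}

\begin{lem}\label{lem:twist}
The linearized flow along the lift of $P_3^m$ has positive rotation number in the frame dual to $(dg,df)$.
\end{lem}
\begin{proof}
For the linearizations $f_1,g_1$ of $f,g$, we have
\[
\dot f_1=\alpha_1f_1+c_1g_1,\qquad \dot g_1=-c_2f_1+\alpha_2g_1.
\]
With $U=4u$, on the first quarter of the orbit,
\[
c_1=\frac{U_y^2/p^2-U_{yy}+B_yp}{|U_y|/p+p_*'},\qquad
c_2=\frac{U_x^2/v^2-U_{xx}+B_x|v|}{|U_x/v|+|v_*'|}.
\]
Both are positive by the two monotonicity computations in Lemma~\ref{lem:signs}. By reversibility, $\alpha_1$ and $\alpha_2$ have mean zero. Positive periodic rescalings of $f_1$ and $g_1$ remove them. The argument of $g_1+if_1$ then increases strictly.
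\end{proof}

\subsection{The Earth side}\label{sec:earth}
Use the Earth-centered coordinates of \eqref{eq:centered} on $\{\xi\ge0.7\}$, and put $q=z^2$. Let $p=\dot q+iq$, with polar components $p_r,p_\theta$. Following McGehee \cite{McG}, define
\[
h^2=2k'-2rp_\theta,\qquad \zeta=z\,(h+p_\theta-ip_r),\qquad \Phi=2\arg\zeta.
\]
The function $\zeta$ is smooth at collisions. By \eqref{eq:k}, $3+5.7\eta^2\le2k'\le3.25$. By \eqref{eq:earthspeed}, $\sqrt r\,V\le(1-r)\sqrt{2+r}$. Hence
\[
h^2\ge2k'-2r^2-2(1-r)\sqrt{r(2+r)}\ge(1.25-0.25r)^2+5.7\eta^2,
\]
and so
\begin{equation}\label{eq:h}
h-r\ge1.25(1-r)+2.2\eta^2.
\end{equation}

The energy relation reads $|p|^2+h^2=2W$, where $W=m/r+\mu T$. Using it, we obtain, in the original time,
\begin{equation}\label{eq:zeta}
\dot\zeta=\frac i2\Big(\frac hr-1\Big)\zeta+\frac{\mu z}r\Big(\Big(1-\frac rh\Big)T_\theta-i(rT)_r\Big).
\end{equation}
The last term has modulus at most $\mu\mathcal K/\sqrt r$, where
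\[
\mathcal K=|(rT)_r+iT_\theta|=\big|(1-q)^{-1/2}(1-\bar q)^{-3/2}-1-\tfrac12q-\tfrac32\bar q\big|.
\]
The power series and the triangle inequality give, respectively,
\begin{equation}\label{eq:tide}
\mathcal K\le(1-r)^{-2}-1-2r,\qquad \mathcal K\le r_2^{-2}+|1+2q_1-iq_2|.
\end{equation}

\begin{lem}\label{lem:phase}
Suppose $|\zeta|\ge0.03$. Then $r\dot\Phi>0$ if $r_2\ge2\eta$, and $r\dot\Phi\ge0.7\sqrt r\,V$ if $(\operatorname{Re}z)^2\le\frac12$. If $r_2\le2\eta$, then $\Phi$ is within $0.85$ of $2\pi\mathbb Z$.
\end{lem}
\begin{proof}
By \eqref{eq:zeta}, $r\dot\Phi\ge h-r-e$, where $e=2\mu\mathcal K\sqrt r/|\zeta|$.

Let $r\ge0.6$. Then $p_\theta\ge r-V>-0.24$, so $h+p_\theta\ge1.5$ and $e\le\frac43\mu\mathcal K$. If $r_2\ge2\eta$, then $e\le\eta+1.94\eta^2$. Positivity follows from \eqref{eq:h} and \eqref{eq:earthspeed}. If $(\operatorname{Re}z)^2\le\frac12$, then $r_2^2\ge0.56$ and $q_1\le0.4$. So $\mathcal K\le3.81$ and $e\le2.46\eta^2$. Hence $r\dot\Phi\ge1.2125(1-r)\ge0.7\sqrt r\,V$.

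Let $r\le0.6$. Then $1.96\le2rW\le2$ and $e\le6.28\mu/|\zeta|$. If $p_\theta\ge0$, then $|\zeta|^2=2rW+2rhp_\theta\ge1.96$. So $e<2.2\eta^2$, and \eqref{eq:h} suffices. If $p_\theta\le0$, then $h\ge\sqrt3$ and $h-r-0.7\sqrt r\,V>0.6$. This exceeds $e$ when $|\zeta|\ge0.14$. When $|\zeta|\le0.14$, the energy relation gives $\sqrt r\,h\le1.073$. So $r<0.39$ and $e<0.015/|\zeta|\le0.5$.

Finally, let $r_2\le2\eta$. Then $r\ge0.678$, $V\le1.99(1-r)$ and $h+r\ge1.75$. Modulo $2\pi$,
\[
|\Phi|\le|\theta|+2\arcsin\frac V{h+r}\le|\theta|+2.33(1-r).
\]
Since $r_2^2=(1-r)^2+4r\sin^2(\theta/2)$, the Cauchy--Schwarz inequality bounds this by $2.635\,r_2<0.85$.
\end{proof}

\begin{lem}\label{lem:core}
The set $\mathcal T=\{|\zeta|\le0.03\}$ is a solid torus with coordinates $(\arg z,\zeta)$. It contains the lift of a retrograde orbit $P_3^e$. Every contractible periodic orbit whose lift meets $\mathcal T$ has $\rho>1$.
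\end{lem}
\begin{proof}
Work on $\mathcal T'=\{|\zeta|\le0.05\}$, where $r<0.39$ by the preceding proof. Put $\chi=\zeta e^{-i\theta/2}$ and $a=\sqrt r\,h$. Then
\[
a^2+|a-\chi|^2=2rW,\qquad a^2=2k'r+2r^{3/2}(a-\operatorname{Re}\chi).
\]
The second equation makes $r$ a function of $a$, with derivative between $0$ and $1$. The first then has a unique regular solution for given $(\theta,\chi)$, because $|(2rW)_r|<0.03$. This gives the coordinates, together with the bounds
\[
0.964<a<1.025,\qquad 0.952<-\sqrt r\,p_\theta\le\sqrt r\,|p|<1.035,\qquad 0.22<r<0.265.
\]
So $\varphi=-\theta$ satisfies $7.97<\dot\varphi<11.04$. By \eqref{eq:zeta} and \eqref{eq:tide},
\begin{equation}\label{eq:chi}
\Big|\dot\chi-i\Big(\dot\varphi-1+\frac{\operatorname{Re}\chi}{2r^{3/2}}\Big)\chi\Big|<10^{-3}\dot\varphi.
\end{equation}

Start on the outer ray with $\chi\in[-0.025,0.025]$, and let $\varphi$ increase by $\pi$. By \eqref{eq:chi}, $\chi$ is rotated by an angle in $[\pi-0.445,\pi-0.234]$, up to an error less than $0.0032$. Since $0.025\sin0.234>0.0057$, the final value of $\operatorname{Im}\chi$ changes sign over the interval of initial values. A zero gives an arc perpendicular to the axis at both ends. Its reflection closes it to the orbit $P_3^e$.

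The second variation on a normal displacement $n$ is $\int\dot n^2-\Theta n^2$, with Hill's coefficient
\[
\Theta=3(\Omega_{\mathbf n}/V-1)^2-W_{\mathbf{nn}}.
\]
Here $\mathbf n$ is the left unit normal. On $\mathcal T'$ we have $-r^2\Omega_{\mathbf n}>0.965$, $\sqrt r\,V<1.035+r^{3/2}$ and $r^3W_{\mathbf{nn}}\le2$. So $r^3\Theta>0.7$, and
\[
\Theta/\dot\varphi>4.3>\tfrac14\max\dot\varphi.
\]
Thus the second variation is negative on any $n\neq0$ supported in $\mathcal T'$ with $\int n_\varphi^2\,d\varphi\le\frac14\int n^2\,d\varphi$.

If a contractible orbit stays in $\mathcal T'$, its period in $\varphi$ is a multiple of $4\pi$. Then $1$, $\cos\frac\varphi2$, $\sin\frac\varphi2$ span a negative space. If it meets $\mathcal T$ and leaves $\mathcal T'$, then by \eqref{eq:chi} it contains an arc in $\mathcal T'$ of $\varphi$-length at least $20>6\pi$. Three disjoint arches of $\sin\frac\varphi2$ on this arc span a negative space.
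\end{proof}

\begin{prop}\label{prop:earth}
A contractible periodic orbit in the Earth chamber that meets the outer ray has $\rho>1$ or nonzero linking number with $P_3^e$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:core}, we may assume that its lift avoids $\mathcal T$. The linking number is then, up to sign, the winding number of $\zeta$. Suppose that it vanishes, so that $\Phi$ is a periodic real function. By Lemma~\ref{lem:phase}, $\Phi$ increases strictly outside the intervals $2\pi j+[-0.85,0.85]$. Hence it stays in one of them.

At a maximum of $\Phi$ we have $r_2<2\eta$, and so $(\operatorname{Re}z)^2>\frac12$. The orbit therefore contains an arc in $\{(\operatorname{Re}z)^2\le\frac12\}$ that runs from the boundary of this strip to $\operatorname{Re}z=0$ and back to the boundary. On it $d\Phi\ge1.4|dz|$. So $\Phi$ increases by at least $1.4\sqrt2>1.7$, a contradiction.
\end{proof}

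\section{Contact forms and dividing spheres}\label{sec:contact}
\subsection{Dividing spheres}
\begin{prop}\label{prop:sphere}
For $L_1<E\le L_2$, and slightly beyond, $\Lambda_E$ is a single positive hyperbolic orbit $P_{1,2}$ with $\rho=1$. It is the equator of a smooth $\mathcal R$-invariant sphere $\mathcal S_1$ over $I$ that separates the two sides of the neck. The flow crosses the two hemispheres transversally and in opposite directions.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:apriori}, $|F_\ell|\le1$ on $\Lambda_E$. Since $K>2$ on the axis in $I$, this gives $F^2\le2\min F^2$ there. So $\Lambda_E$ shrinks to the Lagrange point as $E\downarrow L_1$. For $E$ near $L_1$ it is therefore the Lyapunov orbit \cite{Con}.

For every $E$, the set $\Lambda_E$ is isolated and hyperbolic. By structural stability \cite[Chapter~18]{KH}, the energies at which it is a single periodic orbit form an open and closed set. The rotation number is constant along a hyperbolic family. By continuity, the two branches of each invariant manifold leave the block on opposite sides.

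By Moser's theorem \cite{Mos}, there are analytic symplectic coordinates $(\vartheta,j,x_+,x_-)$ near $P_{1,2}$, with $\vartheta$ an angle, in which
\begin{equation}\label{eq:normal}
H_\mu=\mathcal F(x_+x_-,j),\qquad \partial_1\mathcal F>0,\quad \partial_2\mathcal F>0.
\end{equation}
After choosing signs, $\mathcal R$ differs from $(\vartheta,j,x_+,x_-)\mapsto(-\vartheta,j,-x_-,-x_+)$ by the time-one map of a function of the two actions. Conjugating by half of this flow removes the difference.

Consider the disk of points that enter the block from the Earth side. The stable manifold meets it in a circle. Off this circle the exit map is continuous. So the outer annulus returns to the Earth side, and the inner disk transits. Choose one point on each transit orbit, smoothly, and on $\{x_+=x_-\}$ for orbits near the circle. This gives an open hemisphere. Its union with $P_{1,2}$ and with its $\mathcal R$-image is the required sphere.
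\end{proof}

Slightly above $L_2$, the same construction in the normal form at $l_2$ gives a small sphere $\mathcal S_2$ with equator $P_{2,2}$.

\subsection{The contact form}
\begin{lem}\label{lem:contact}
For $E\ne L_2$ in our range, the regularized flow on $\M_{\mu,E}$ is a reparametrized Reeb flow of a contact form $\alpha$ with $d\alpha=\omega$. Each chamber is contactomorphic to the standard $\RP^3$ with one or two balls removed.
\end{lem}
\begin{proof}
If $E>L_2$, subtract from $\Omega$ a steep function of $q_1$, just beyond $\mathcal S_2$. We choose it so that the component becomes compact and regular and \eqref{eq:S} still holds. This does not change $\Omega_{q_2}=-(S-1)q_2$.

The primitive $\lambda_0=\dot q_1\,dq_1+(\dot q_2+2q_1)\,dq_2$ of $\omega$ is smooth on the regularized level. The function $\psi=q_2(\dot q_2+2q_1)$ is continuous there. Away from collisions,
\[
\lambda_0(X_H)-\dot\psi=\dot q_1^2+(S-1)q_2^2\ge0.
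\]
The right side does not vanish identically on any orbit segment. By compactness, $\lambda_0$ has positive integral over every sufficiently long segment. So its average $\alpha$ under the regularized flow over a long time is a contact form. This is the usual averaging argument; compare \cite{McD}.

On the double cover, the level bounds the compact domain $\{p^2+v^2\le2U\}$ of Section~\ref{sec:pcr}, which is a strong filling. So $\alpha$ is tight. Cutting a tight manifold along spheres and filling in standard balls preserves tightness, and $\RP^3$ has only one tight structure; see \cite{Gei,AFKP}.
\end{proof}

\begin{lem}\label{lem:planes}
After a $C^0$-small exact change of $\alpha$, there is an adapted $J$ for which all dividing hemispheres are projections of nicely embedded finite energy planes.
\end{lem}
\begin{proof}
On an open hemisphere $D$, the form $d\alpha$ is an area form. Write $\alpha|_D=\iota_Yd\alpha$. The field $Y$ has positive divergence and points outward near the equator.

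Add to $\alpha$ the differential of a $C^1$-small function. We can arrange that the zeros of $Y$ are nondegenerate, and that near each of them $\alpha|_D=a_1x_1\,dx_2-a_2x_2\,dx_1$ with real $a_1,a_2$. At a focus, this is done by moving the linear part towards a multiple of the identity, slowly in $\log|x|$. This creates no new zeros.

Positive divergence excludes closed orbits and cycles of saddle connections. So $Y$ is gradient-like. Near the equator, choose coordinates $(\vartheta,y)$ on the sphere in which $\alpha=e\,d\vartheta$ with $e>0$, and the equator is $y=0$. Take a function $a$ that increases strictly along $Y$ away from its zeros. We may require that, up to additive constants, $a=\frac12(a_1x_1^2+a_2x_2^2)$ near the zeros and $a=-\log|y|$ near the equator.

The equation $\alpha\circ j=da$ defines a complex structure $j$ on $D$, which is the standard one near the zeros. Transfer it to $\ker\alpha$ by projecting along the Reeb field $R_\alpha$. Then $(a,\mathrm{id}_D)$ is holomorphic.

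By \eqref{eq:normal}, $e_y$ vanishes exactly to first order at $y=0$. So $\partial_\vartheta-eR_\alpha=yY'$, where $Y'$ is a smooth section of $\ker\alpha$, independent of $\partial_y$. The transferred structure is $J\partial_y=-Y'/e$. It is smooth and compatible across the equator, and we extend it to the whole level.

The end of $D$ is bi-Lipschitz to a flat half-cylinder. So $(D,j)$ is a plane, and its energy is the action of the equator. The two hemispheres approach the equator from opposite directions, since the sphere is smooth.
\end{proof}

\section{Retrograde orbits and the proofs of the main results}
\subsection{Retrograde orbits}\label{sec:retro}
Each of $P_3^e$ and $P_3^m$ is the tangent lift of a simple closed curve around its primary. Such an orbit is $2$-unknotted with self-linking number $-\frac12$. To see this, cap the necks by lowering the potential. Then deform the system and the curve, equivariantly on the double cover, to a harmonic oscillator and its circular orbit. The knot type and the framing given by rotating the velocity are preserved. Giroux elimination gives the $2$-disk required in Theorem~\ref{thm:crit}, as in \cite[Section~3.1]{LS25} and \cite[Section~6.1]{LS}.

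Lemma~\ref{lem:core} gives $\rho((P_3^e)^2)>1$. For $E<L_2$, the lift of $P_3^m$ bounds the disk $\{f=0,\ g>0\}$, which is transverse to the flow. So the frame in Lemma~\ref{lem:twist} is the positively oriented Seifert frame. The lift has self-linking number $-1$. Hence $\rho((P_3^m)^2)$ equals $1$ plus the rotation number in that frame, and exceeds $1$. By continuity, this identity also holds at $E=L_2$.

\subsection{Proof of Theorem~\ref{thm:A}}
Combine Propositions~\ref{prop:avoid} and~\ref{prop:sphere}.

\subsection{Proof of Theorem~\ref{thm:B}}
Conditions (1) and (2) of Theorem~\ref{thm:crit} hold in both chambers, by Sections~\ref{sec:contact} and~\ref{sec:retro}. By Theorem~\ref{thm:A}, a periodic orbit in the interior of a chamber meets the outer ray of that chamber. So condition (3) follows from Propositions~\ref{prop:moon} and~\ref{prop:earth}. The two resulting almost complex structures agree near $\mathcal S_1$, and the two foliations glue.

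The dynamical assertions follow from the foliation by \cite[Lemmas~6.3, 6.4 and Proposition~6.5]{LS}. That proposition concerns an analytic reversible flow on a foliated, $\mathcal R$-invariant chamber, with a reversible normal form near each boundary orbit. For a boundary orbit of strictly maximal action, it gives infinitely many homoclinic and periodic orbits in the chamber. If the branches do not coincide, it also gives transverse homoclinic orbits and positive entropy.

In \cite{LS} the normal form comes from the equilibrium. The proofs use it only near the periodic orbit, to obtain the logarithmic twist of the local passage. So \eqref{eq:normal} serves in its place.

\subsection{Proof of Theorem~\ref{thm:C}}
Fix $\mu$ and let $E$ be slightly above $L_2$. Section~\ref{sec:neck}, Section~\ref{sec:earth} and Section~\ref{sec:contact} apply as they stand.

On a fixed neighborhood of $l_2$, we have $\Omega_{q_2q_2}<0$, and $P_{2,2}$ is the only complete orbit. Any other orbit that enters a much smaller neighborhood $\mathcal U$ spends a long time in the fixed one. On variations $n$ of $q_2$ supported in this time interval, the second variation is $\int\dot n^2+\Omega_{q_2q_2}n^2$. This has three negative directions if $\mathcal U$ is small enough. So every contractible periodic orbit that meets $\mathcal U$, other than covers of $P_{2,2}$, has $\rho>1$.

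In the coordinates of Section~\ref{sec:moon}, take $\mathcal U$ to be a small cap $\{|y|>\mathrm{const}\}$ of the Hill region in the zone. At $E=L_2$, the inequalities \eqref{eq:u3} are strict outside $\mathcal U$. So they persist for slightly larger $E$, as do the other estimates of that section. The shooting arcs avoid $\mathcal U$, since $p\ge\frac83\epsilon y^3$ on them. Hence $P_3^m$ exists and has $\rho((P_3^m)^2)>1$, and Proposition~\ref{prop:moon} holds for orbits that avoid $\mathcal U$.

Theorem~\ref{thm:crit} now gives a $2-3-2$ foliation of the Moon chamber. It glues to the $2-3$ foliation of the Earth chamber.

As $E\downarrow L_2$, the action of $P_{2,2}$ tends to zero, while that of $P_{1,2}$ has a positive limit. This gives the action inequality. The assertions about $P_{1,2}$ follow as before. Those about $P_{2,2}$ and about heteroclinic orbits follow from the proof of \cite[Proposition~6.6]{LS}. Besides the ingredients listed above, that proof uses the action inequality and the transit disks, which we constructed in Proposition~\ref{prop:sphere}.

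All choices are locally uniform in $\mu$. So a single $\epsilon_0$ works on any interval $[\mu_1,1/80]$ with $\mu_1>0$. For small enough $\mu_1$, the range $\mu<\mu_1$ is covered by \cite[Theorem~1.3]{LS}.

\end{document}
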